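# Okounkov's conjecture on the quantum cohomology of symplectic resolutions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the small equivariant quantum product of every conical symplectic resolution is a rational function of the Kähler parameters, as predicted by Braverman, Maulik and Okounkov. We also prove Okounkov's sharper conjecture that quantum multiplication by divisors is governed by finitely many Kähler roots. No quiver presentation or Hamiltonian torus action is assumed.

## 1. Introduction

A *conical symplectic resolution* is a smooth complex variety $X$ of dimension $2n>0$, with an algebraic symplectic form $\omega$ and an action of $\mathbb S=\mathbb C^*$, such that:

- $\pi:X\to X_0=\operatorname{Spec}\mathbb C[X]$ is projective and birational;
- $\mathbb S$ contracts $X_0$ to a point $0$;
- $\omega$ has weight $\ell>0$.

Let $A$ be a torus, possibly trivial, whose action preserves $\omega$ and commutes with $\mathbb S$. Put $T=A\times\mathbb S$, and let $\hbar\in H^2_T(\mathrm{pt})$ be the weight of $\omega$. Let $Z=X\times_{X_0}X$ be the Steinberg variety and $\Lambda=H_2(X,\mathbb Z)/\text{torsion}$. Write $\star$ for the small quantum product on $H_T^*(X)$.

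**Theorem.** *For every conical symplectic resolution there are a finite set $\Delta\subset\Lambda$ of effective classes and $2n$-dimensional cycles $N_\alpha$ on $Z$, $\alpha\in\Delta$, with integer coefficients, such that:*

*(i) For every $D\in H^2_T(X)$,*
$$D\star{}=D\cup{}+\hbar\sum_{\alpha\in\Delta}(D\cdot\alpha)\,\frac{q^\alpha}{1-q^\alpha}\,N_\alpha .$$

*(ii) Every structure constant of $\star$ is a rational function of $q$ whose denominator is a product of factors $1-q^\alpha$ with $\alpha\in\Delta$.*

### Previous results

Braverman, Maulik and Okounkov [BMO, §§1.5–1.6] proved that the quantum part of $D\star$ is a formal series of cycles on $Z$, supported on the coroot rays. They predicted that it is rational. Okounkov conjectured the form (i) in [O1, §2.3.4]. His ICM address [O2] records that even rationality remains a conjecture in general; see also [Kam].

Formula (i) has been proved by explicit computation for:

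- Hilbert schemes of $\mathbb C^2$ [OP] and of $A_n$-surfaces [MOb];
- Springer resolutions [BMO] and $T^*(G/P)$ [Su];
- hypertoric varieties [MS];
- Nakajima quiver varieties [MO];
- resolved slices in affine Grassmannians [Da].

More recent work treats quiver varieties with potential [COZZ] and shift operators for cotangent bundles of flag varieties [CCCL]. To my knowledge, neither (i) nor (ii) was known for general $X$.

Okounkov states (i) after a sign change $q^\beta\mapsto\pm q^\beta$. The existence of such a formula does not depend on the signs, since $\frac{-x}{1+x}=\frac{2x^2}{1-x^2}-\frac{x}{1-x}$. We do not construct preferred signs or determine $\Delta$ explicitly.

### Method

Li and Qin [LQ] computed extremal Gromov–Witten invariants of the Gieseker–Uhlenbeck morphism of $\mathbb P^2$. Their key idea, building on Kiem and Li [KL], is that a two-form which is only meromorphic still confines the virtual class to a small locus, and so forces invariants to vanish.

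Our vanishing argument resembles theirs. We work with bundles over $\mathbb P^1$ on which $\omega$ takes values in $\mathcal O(k)$, so that it becomes a meromorphic form. Its Hamiltonian flows confine the virtual class, and the residue theorem shows that in large degree the remaining locus is too small to carry it (§4). This gives rationality. Riemann–Roch then gives two congruences (§5). Together with a rigidity property of the Seidel element, they force all poles to lie at roots of unity (§6).

## 2. Preliminaries

Coefficients are complex unless stated otherwise. Put $F=\pi^{-1}(0)$. We use the standard formalism of orbifold Gromov–Witten theory [BF, AGV] and the following facts.

**(F1)** $X_0$ has finitely many symplectic leaves. On the preimage of a leaf, $\omega$ is the pullback of the form on the leaf [Kal]. Hence the fibres of $\pi$ are isotropic, and every subvariety of $Z$ is isotropic for $\omega\oplus(-\omega)$.

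**(F2)** $H^*(X)$ is even [BPW]. The $2n$-dimensional cycles on $Z$ form a semisimple algebra under convolution [CG, §8.9]. Hence $H_T^*(X)\cong H^*(X)\otimes H_T^*(\mathrm{pt})$ as a module over this algebra. We fix such an isomorphism.

**(F3)** $X$ has a $T$-equivariant universal symplectic deformation over $H^2(X)$, parametrized by the class of the form. It is projective over its affinization. Its fibres are affine outside finitely many linear hyperplanes [N1, N2].

Let $\lambda:\mathcal X\to\mathbb C$ be the restriction of this deformation to a line through $0$ contained in none of these hyperplanes. The function $\lambda$ and the relative form $\omega$ both have weight $\hbar$.

The affinization map of $\mathcal X$, also denoted $\pi$, is an isomorphism on $\{\lambda\neq0\}$. Its exceptional locus $E\subset X$ has codimension at least $2$ in $\mathcal X$. The form $\omega^n\wedge d\lambda$ trivializes the canonical bundle, so $H^1(\mathcal X,\mathcal O)=0$ by Grauert–Riemenschneider vanishing.

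Fix $T$-homogeneous generators $x_a$ of $\mathbb C[\mathcal X]$, of $\mathbb S$-weights $w_a>0$. For a function $h$, let $\xi_h$ be the vector field along the fibres of $\lambda$ with $\omega(\xi_h,\cdot)=dh$.

The virtual classes of $X$ are Gysin restrictions of those of $\mathcal X$. So the invariants and the pairings of the two spaces differ by the same factor $\hbar$, and their quantum products agree. For $\beta\ne0$ put
$$L_\beta=\mathrm{ev}_*[\overline M_{0,2}(\mathcal X,\beta)]^{\rm vir}\in A_{2n}(Z)_{\mathbb Q},\qquad N_\beta=\sum_{k\mid\beta}\frac{\mu(k)}k L_{\beta/k},$$
where $\mu$ is the Möbius function. The divisor equation and Möbius inversion give
$$D\star{}=D\cup{}+\hbar\sum_\beta(D\cdot\beta)q^\beta L_\beta=D\cup{}+\hbar\sum_\beta(D\cdot\beta)\frac{q^\beta}{1-q^\beta}N_\beta.\tag{1}$$
We have $L_\beta(1)=0$, since this is a class of degree zero supported on $E$.

**(F4)** The classes $\beta$ with $L_\beta\neq0$ lie on finitely many rays [BMO, §1.6]. Indeed, suppose $\beta^\perp$ is not one of the hyperplanes of (F3). Translate our line by a general vector of $\beta^\perp$. The resulting deformation of $\mathcal X$ contains no curve of class $\beta$.

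For (i) we must show that the $N_\beta$ are integral and that almost all of them act by zero on $H^*(X)$.

## 3. Shift operators

We need to shift $\hbar$ by one unit rather than by $\ell$ units, so we pass to the orbifold $[\mathcal X/\mu_\ell]$. Its state space
$$\mathcal H=\bigoplus_{g\in\mu_\ell}H_T^*(\mathcal X^g)$$
is free over $H_T^*(\mathrm{pt})$. The untwisted summand is a subring for $\star$, equal to the quantum cohomology of $X$.

For a line bundle $\mathcal N$ on a smooth projective variety, put
$$\mathcal E(\mathcal N)=[(\mathcal N^\times\times\mathcal X)/\mathbb S],\qquad c\cdot(e,p)=(c^{-\ell}e,cp).$$
This is a bundle with fibre $[\mathcal X/\mu_\ell]$, on which $\lambda$ and $\omega$ take values in $\mathcal N$. Every $\gamma\in\mathcal H$ extends canonically to a class $\tilde\gamma$ on it. Write $\mathcal E_k$ for the case $\mathcal N=\mathcal O_{\mathbb P^1}(k)$.

Fix equivariant lifts of a basis of integral divisor classes. The degrees of the classes $\tilde D$ then assign to each curve a class $\beta\in\frac1\ell\Lambda$. All series below have finitely many terms below any given ample degree. Laurent polynomials may have exponents in $\frac1\ell\Lambda$. Put $\partial_Dq^\beta=(D\cdot\beta)q^\beta$.

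For distinct points $t_1,\dots,t_m\in\mathbb P^1$ define, by $T$-localization,
$$\langle\gamma_1,\dots,\gamma_m\rangle_k=\sum_\beta q^\beta\big\langle[t_1]\tilde\gamma_1,\dots,[t_m]\tilde\gamma_m\big\rangle^{\mathcal E_k}_{0,\beta}.$$
The sum is over classes of degree one over $\mathbb P^1$. Each term is an integral over the space $M$ of stable maps whose $i$-th marking lies over $t_i$.

Suppose that the $i$-th marking maps to a component of $\mathcal X^{g_i}$ of dimension $2n_i+1$. Its age is $n-n_i$, because $g_i$ preserves $\omega$ and $\lambda$. So $M$ has virtual dimension
$$v=2n+1+k(n+1)-\sum_i(n-n_i).\tag{2}$$
The functions $x_a^\ell$ give a proper map
$$\mathsf x:M\to W=\bigoplus_aH^0(\mathbb P^1,\mathcal O(kw_a)).$$

For $m=2$ and $(t_1,t_2)=(0,\infty)$ we also rotate $\mathbb P^1$. Let $z$ be the weight of $T_\infty\mathbb P^1$, and linearize $\mathcal O(k)$ with weight zero at $0$. On the fibre over $\infty$ the parameter $\hbar$ becomes $\hbar+kz$. Define a matrix $S_k(\hbar,z)$, in a fixed basis of $\mathcal H$, by
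$$(S_k\gamma_1,\gamma_2)_{\hbar+kz}=\langle\gamma_1,\gamma_2\rangle_k .$$

The next lemma is the usual formalism of Seidel and shift operators [Se, BMO, Ir, TW]. We derive it from WDVV so that it applies in our orbifold setting.

**Lemma 1.**

*(a) $z\,\partial_DS_k=(D\star_{\hbar+kz})\,S_k-S_k\,(D\star_\hbar)$.*

*(b) $S_0=1$ and $S_{k'}(\hbar+kz,z)\,S_k(\hbar,z)=S_{k+k'}(\hbar,z)$.*

*(c) The element $s=S_{-1}(\hbar,0)1$ is invertible for $\star$, and at $z=0$*
$$\langle\gamma_1,\dots,\gamma_m\rangle_k=(s^{-k}\star\gamma_1\star\dots\star\gamma_{m-1},\gamma_m).$$

*Proof.* (a) Let $\mathbf S$ be the two-point operator of $\mathcal E_k$ in degree one over $\mathbb P^1$, and let $\star_0$ be the product in degree zero. The degree-one part of $[\tilde D\star,[\infty]\star]=0$ is
$$[\tilde D\star_0,\mathbf S]=\big[[\infty]\cup,\partial_D\mathbf S\big].$$
Apply this to $[0]\tilde\gamma_1$ and pair with $[\infty]\tilde\gamma_2$, using $[0][\infty]=0$ and $[\infty]^2=z[\infty]$.

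(b) The constant term of $S_0$ is $1$. Equation (a) determines the remaining terms recursively, so $S_0=1$.

Let $\Sigma$ be the blow-up of $\mathbb P^1\times\mathbb P^1$ at a point of $\{0\}\times\mathbb P^1$. Let $\Sigma_0,\Sigma_\infty$ be the strict transforms of $\{0\}\times\mathbb P^1$ and $\{\infty\}\times\mathbb P^1$. The second projection has a reducible fibre $C_1+C_2$, where $C_1$ meets $\Sigma_0$. Choose $\mathcal N$ with degrees $k,k'$ on $C_1,C_2$ and weight zero along $\Sigma_0$.

Let $\mathbf S_c$ be the two-point operator of $\mathcal E(\mathcal N)$ over $c\in H_2(\Sigma)$. The part of $[C_1\star,\Sigma_\infty\star]=0$ over $C_1+C_2$ is
$$[C_1\cup,\mathbf S_{C_1+C_2}]=[\mathbf S_{C_1},\mathbf S_{C_2}].$$
Apply this to $\Sigma_0\tilde\gamma_1$ and pair with $\Sigma_\infty\tilde\gamma_2$. Since $C_1\cap\Sigma_\infty=C_2\cap\Sigma_0=\emptyset$, one term survives on each side.

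On the left, the point $C_1\cap\Sigma_0$ can be moved along $\Sigma_0$ to a smooth fibre. This gives $-S_{k+k'}$. On the right, the normal bundles $\mathcal O(-1)$ of the $C_i$ have no cohomology, so the invariants are those of the restricted bundles. This gives $-S_{k'}S_k$.

(c) Apply WDVV to $[t_1]\tilde\gamma_1,\ \tilde\gamma,\ [t],\ [t_2]\tilde\gamma_2$, with $t$ general and the other insertions as spectators. A curve of degree zero over $\mathbb P^1$ cannot meet two different fibres, so
$$\langle\gamma\star\gamma_1,\gamma_2,\dots\rangle_k=\langle\gamma_1,\gamma\star\gamma_2,\dots\rangle_k .$$
An insertion $1$ can be removed by the divisor equation. Thus $S_k(\hbar,0)$ is multiplication by an element of the quantum ring, which is $s^{-k}$ by (b). ∎

**Lemma 2 (rigidity).** *For $k<0$, the matrix $S_k$ is polynomial in the equivariant parameters, of degree bounded independently of $\beta$. Moreover*
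$$S_{-1}(\hbar,z)1=\sum_ib_i(q)[F_i],$$
*where the $F_i$ are finitely many subvarieties of $F$ and the series $b_i$ do not depend on any equivariant parameter. There are $\gamma_i\in\mathcal H$ with $b_i=(S_{-1}(\hbar,z)1,\gamma_i)_{\hbar-z}$.*

*Proof.* For $k<0$ we have $W=0$. So $M$ is proper and all maps land in the subbundle with fibre $F$. With (2), this gives the first claim.

For $k=-1$ and $n_1=n$, formula (2) gives $v=n_2$. The second evaluation lands in the intersection of $F$ with a symplectic fixed component of dimension $2n_2$. By (F1) this intersection has dimension at most $n_2$. So the pushforward of the virtual class is a combination, with constant coefficients, of its $n_2$-dimensional components $F_i$.

Finally, $H_T^*(\mathcal X^g)\to H^*(\mathcal X^g)=H^*(F^g)$ is onto. Lift classes dual to the $[F_i]$ to obtain the $\gamma_i$. ∎

## 4. The vanishing theorem

**Proposition 3.**

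*(a) For $k\geq1$, $S_k(\hbar,z)$ is a Laurent polynomial in $q$.*

*(b) If $\gamma_{n+3}$ is untwisted, then $\langle\gamma_1,\dots,\gamma_{n+3}\rangle_n$ is a Laurent polynomial in $q$.*

We prove both parts together. In (b), $k=n$ and $m=k+3$. Fix the sectors of the markings, and put
$$U=\mathbb P^1\setminus\{t_1,\dots,t_m\},\qquad U_1=U\cup\{t_1\},\qquad U_2=\mathbb P^1\setminus\{t_1\}.$$
In (a), also choose distinct auxiliary points $t_3,\dots,t_{k+2}\in U$, and set $g_i=1$ and $n_i=n$ for them. In both cases
$$v=k+1+\sum_{i\le k+2}n_i.\tag{3}$$
It suffices to show that $(\mathsf x,\mathrm{ev})_*[M]^{\rm vir}$ vanishes in the equivariant Chow group when $\beta$ has large degree.

### Step 1. Regluing by Hamiltonian flows

Regluing is used as a substitute for generic perturbation in [Pa]. We need it only to finite order.

A point of $M$ consists of a twisted curve $C\to\mathbb P^1$, an $\ell$-th root $\mathcal R_C$ of $\mathcal N=\mathcal O(k)$, and a section $f$ of the associated $\mathcal X$-bundle. The monodromies $g_i$ determine an orbifold line $\mathcal C$ with a root $\mathcal R$. The main component of $C$, with its root, is isomorphic to $(\mathcal C,\mathcal R)$. The other components form trees, which we call bubbles. By stability, each bubble is mapped nonconstantly into $E$.

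Replace $M$ by the étale $\mu_\ell$-cover on which an isomorphism of roots $\mathcal R_C\cong\mathcal R$ over $U$ is chosen. Replace the rotation torus by a finite cover so that it still acts. Evaluations are defined up to $\mu_\ell$; this affects neither dimensions nor $\omega$, and we suppress it.

Let $\mathfrak M$ be the smooth Artin stack of all these data except $f$. The virtual class is defined by the obstruction theory $R\Gamma(C,f^*T\mathcal X)$ relative to $\mathfrak M$.

On the $\mathcal X$-bundle over $\mathcal C$, the function $x_a$ takes values in $\mathcal R^{w_a}$. Put
$$\mathcal F=\bigoplus_a\mathcal R^{w_a-\ell}\otimes\Omega_{\mathbb P^1}\Big(\sum_it_i\Big),$$
where the sum includes the auxiliary points. Choose a finite-dimensional torus-invariant subspace $P\subset\bigoplus_a\Gamma(U,\mathcal R^{\ell-w_a})$ with the following property.

> **(P)** Let $K\supset\mathbb C$ be a field and $t\in\mathbb P^1(K)$. If $\phi\in H^0(\mathcal F_K(t))$ satisfies $\operatorname{Res}_{t_1}\sum_a\rho_a\phi_a=0$ for all $\rho\in P$, then $\phi=0$.

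Such a $P$ exists. A nonzero $\phi_a$ has one of finitely many orders at $t_1$, and for each order we include a section $\rho_a$ that gives the product a simple pole. In case (a) these sections can be monomials.

For $r\in P$ put $H_r=\sum r_ax_a$. Both $H_r$ and $\omega$ take values in $\mathcal N$, so $\xi_{H_r}$ is a vector field on the bundle over $U$. Over $P\times\operatorname{Spec}\mathbb C[\varepsilon]/\varepsilon^j$, reglue the bundles over $C|_{U_1}$ and $C|_{U_2}$ by
$$\Phi=\exp(\varepsilon\,\xi_{H_r}).$$
This preserves $\lambda$ and $\omega$.

Let $M_j$ be the stack of stable sections of the reglued bundle. It is a nilpotent thickening of $M_1=M\times P$. It carries the usual perfect obstruction theory relative to $\mathfrak M\times P\times\operatorname{Spec}\mathbb C[\varepsilon]/\varepsilon^j$. The construction is equivariant, with $\varepsilon$ of weight zero.

### Step 2. The support of the virtual class

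This step plays the role of cosection localization. Let $O\subset M\times P$ be the open set of points near which $\varepsilon^j=0$ on $M_{j+1}$ for some $j$. Let $G$ be its complement.

*The class $[M]^{\rm vir}\times[P]$ restricts to zero on $O$.* By noetherianity one $j$ works on all of $O$. Then $M'=M_i|_O$ is independent of $i\geq j$. In a local embedding, $\varepsilon^{2j}$ lies in the square of the ideal of $M'$. So the truncated cotangent complexes of $M'$ over $\mathbb C[\varepsilon]/\varepsilon^{2j}$ and over $\mathbb C[\varepsilon]$ agree.

Thus $M'$ has a perfect obstruction theory relative to $\mathfrak M\times P\times\mathbb A^1$. By base change [BF, §7], our class on $O$ is $0^![M']^{\rm vir}$. This vanishes, because $M'$ lies set-theoretically over $0\in\mathbb A^1$, whose normal bundle is equivariantly trivial.

By excision, $[M]^{\rm vir}\times[P]$ comes from $G$. Let $\Theta=(\mathsf x,\mathrm{ev},r)$, a proper map on $M\times P$. By homotopy invariance it now suffices to prove
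$$\dim\Theta(G)<v+\dim P\quad\text{when $\beta$ has large degree.}\tag{4}$$

### Step 3. Arcs and their derivatives

Take the generic point of a component $G'$ of $G$, on an étale chart. The inverse limit of the completed local rings of the $M_j$ is a complete noetherian local ring in which $\varepsilon$ is not nilpotent. Normalize a one-dimensional integral quotient in which $\varepsilon\ne0$.

This gives a formal stable section over $K[[\sigma]]$, where $K$ is a finite extension of $\mathbb C(G')$. After a finite extension we may assume that $\varepsilon$ is a power of $\sigma$ and that the nodes of the generic curve are defined over $\mathsf K=K((\sigma))$.

Apply Grothendieck's existence theorem on each chart, invert $\sigma$, and restrict to the main component. We obtain sections $u_1,u_2$ over the rings $(\mathcal O(U_j)\otimes K)((\sigma))$, with their orbifold structures, such that $u_2=\Phi(u_1)$. These rings form an affinoid cover of $\mathbb P^1_{\mathsf K}$. The series $x_a(u_j)$ contain no negative powers of $\sigma$.

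The sections $\lambda(u_j)$ glue to $\lambda(u)\in H^0(\mathbb P^1_{\mathsf K},\mathcal O(k))$. By GAGA the pullbacks of the tangent bundles glue to an exact sequence of vector bundles on $\mathcal C_{\mathsf K}$:
$$0\to\mathcal T^{\rm rel}\to\mathcal T\to\mathcal O(k)\to0 .$$

Let $\mathbb D=\operatorname{Der}_{\mathbb C}(K)\otimes_K\mathsf K$, acting on series in $\sigma$ through their coefficients. For $\delta\in\mathbb D$ put $\eta_j=\delta u_j$ and $\dot r=\delta r$. Differentiating the gluing relation gives
$$\eta_2=d\Phi\big(\eta_1+\varepsilon\,\xi_{h_{\dot r}}\big),\qquad h_\rho=\int_0^1\exp(y\varepsilon\xi_{H_r})^*H_\rho\,dy=H_\rho+O(\varepsilon).\tag{5}$$

Extend $\mathsf x$ to the arc by applying a fixed $\mathbb C$-linear projection onto $W$ to $(x_a(u_1)^\ell)_a$. Then $\Theta$ is a $K[[\sigma]]$-point that reduces to the generic point of $\Theta(G')$. Rank can only drop under reduction, so
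$$\dim\Theta(G')\le\operatorname{rank}_{\mathsf K}(\delta\mapsto\delta\Theta).\tag{6}$$

We use two elementary observations.

- **Tangency.** A $\mathsf K$-point of a complex variety lies over the generic point of some subvariety. Its derivatives along $\mathbb D$ are tangent to that subvariety.
- **Leading terms.** Let $\phi_j$ be Laurent series in $\sigma$ whose coefficients are sections over $U_j$ of a fixed bundle on $\mathcal C_K$. If they are nonzero and $\phi_2=(1+O(\sigma))\phi_1$, then their leading coefficients glue to a nonzero global section.

Below, $\operatorname{Res}_{t_1}$ is taken coefficient by coefficient after expanding in $\sigma$.

**Lemma 4.** *Let $t\in\mathbb P^1(\mathsf K)$, and let $\theta$ be a section of $\mathcal T^{\rm rel}\otimes\mathcal N^{-1}\otimes\Omega_{\mathbb P^1}(\sum t_i+t)$. If $\operatorname{Res}_{t_1}dh_\rho(\theta_1)=0$ for all $\rho\in P$, then $dx_a(\theta_j)=0$ for all $a$ and $j$.*

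*Proof.* Put $\phi_j=(dx_a(\theta_j))_a$. Since $\Phi^*x_a=x_a+O(\varepsilon)$, with coefficients polynomial in the $x_b$, we have $\phi_2=(1+O(\sigma))\phi_1$. Clear the pole at $t$ by a linear form with nonzero reduction.

If $\phi\neq0$, its leading coefficient is then a nonzero section of $\mathcal F_K(\bar t)$, where $\bar t$ is the reduction of $t$. Since $h_\rho=H_\rho+O(\varepsilon)$, this section is annihilated by $P$. This contradicts (P). ∎

### Step 4. The case $\lambda(u)=0$

Choose a nowhere vanishing section $\vartheta$ of the degree-zero bundle $\mathcal N^{-1}\otimes\Omega_{\mathbb P^1}(t_1+\dots+t_{k+2})$. We apply the residue theorem to the meromorphic form $\omega\otimes\vartheta$.

Let $e_i=\delta(\mathrm{ev}_i)\in TX^{g_i}$. At an auxiliary point, $\mathrm{ev}_i$ means $u_2(t_i)$. Define $p_\delta\in P_{\mathsf K}^*$ by
$$p_\delta(\rho)=\operatorname{Res}_{t_1}\Big(dh_\rho\big(\eta_1+\tfrac\varepsilon2\xi_{h_{\dot r}}\big)\,\vartheta\Big).$$
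For two derivations $\delta,\delta'$, equation (5) gives
$$\operatorname{Res}_{t_1}\big((\omega(\eta_2,\eta_2')-\omega(\eta_1,\eta_1'))\vartheta\big)=\varepsilon\big(p_{\delta'}(\dot r)-p_\delta(\dot r')\big).$$
The pair $(u(t_i),\mathrm{ev}_i)$ lies in $Z$, so $\omega(\eta(t_i),\eta'(t_i))=\omega(e_i,e_i')$ by (F1). The residue theorem for $\omega(\eta_2,\eta'_2)\vartheta$ therefore reads
$$\sum_{i\le k+2}(\operatorname{Res}_{t_i}\vartheta)\,\omega(e_i,e_i')+\varepsilon\big(p_{\delta'}(\dot r)-p_\delta(\dot r')\big)=0 .$$
So the map $\delta\mapsto((e_i)_{i\le k+2},\dot r,p_\delta)$ has isotropic image in a symplectic vector space. Its rank is at most $\sum_{i\le k+2}n_i+\dim P$.

On its kernel, Lemma 4 applied to $\eta\vartheta$ gives $dx_a(\eta)=0$. Hence $\delta\mathsf x=0$ there. In case (b), the remaining vector $e_{k+3}$ is then tangent to a fibre of $\pi$ on a subvariety of $X$, at the generic point of that subvariety. This contributes rank at most $n=k$.

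In both cases the rank in (6) is at most $k+\sum_{i\le k+2}n_i+\dim P$. By (3) this is less than $v+\dim P$.

### Step 5. The case $\lambda(u)\ne0$, with a bubble on the generic curve

If some markings lie on bubbles, let $J$ be the set of the corresponding $t_i$. Otherwise let $J=\{t\}$, where $t$ is the attaching point of one bubble. The points of $J$ are zeros of $\lambda(u)$, so $|J|\le k$.

We evaluate sections at a point of $J$ in the first chart if the point reduces to $t_1$, and in the second chart otherwise. Let $\mathbb V$ be the space of all solutions $(\dot r,\eta_1,\eta_2)$ of the linear equation (5).

*Claim: $\dim\mathbb V=\chi(\mathcal T)+\dim P$, and the evaluation $\mathbb V\to H^0(\mathcal T|_J)$ is onto.*

It suffices to show that the map $P_{\mathsf K}\to H^1(\mathcal T(-J))$ defined by (5) is onto. Since $H^1(\mathcal O(k-|J|))=0$, we may replace $\mathcal T$ by $\mathcal T^{\rm rel}$. By Serre duality and $\omega$, a functional annihilating the image is a section $\theta$ as in Lemma 4. So $dx_a(\theta)=0$ for all $a$. The $x_a$ embed $\{\lambda\neq0\}$ in affine space, so $\theta=0$. This proves the claim.

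Suppose no marking lies on a bubble. Then $\chi(\mathcal T)=v$, and $\delta\Theta$ is determined by $(\dot r,\eta)$. Since $u(t)\in E$, the vector $\eta(t)+(\delta t)u'(t)$ lies in a fixed subspace of codimension at least $2$. So $\eta(t)$ lies in a fixed proper subspace. By the claim, the rank in (6) is less than $v+\dim P$.

Suppose instead that $J$ consists of marked points. For $t_i\in J$, let $2n_i'$ be the dimension of $X^{g_i}$ at $u(t_i)$. Orbifold Riemann–Roch gives
$$\chi(\mathcal T)=v+\sum_{t_i\in J}(n_i'-n_i).$$
Here $\delta\Theta$ is determined by $(\dot r,\eta)$ and the vectors $\delta\,\mathrm{ev}_i$ for $t_i\in J$. By (F1), the pairs $(\eta(t_i),\delta\,\mathrm{ev}_i)$ lie in an isotropic subspace of $TX^{g_i}\oplus TX^{g_i}$, of dimension at most $n_i'+n_i$. By the claim, the values $\eta(t_i)$ range freely, on $\mathbb V$, over spaces of dimension $2n_i'+1$. So the rank in (6) is at most
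$$\dim\mathbb V+\sum_{t_i\in J}\big(n_i'+n_i-(2n_i'+1)\big)=v+\dim P-|J|.$$

### Step 6. The case $\lambda(u)\neq0$, with no bubble on the generic curve

We show that this occurs only in bounded degree. Let $\mathcal L$ be an equivariant ample line bundle on $\mathcal X$. Choose homogeneous generators $y_b$ of the $\mathbb C[\mathcal X]$-module $\Gamma(\mathcal X,\mathcal L^{-1})$, of weights $d_b$. They have no common zero on $\{\lambda\ne0\}$. Choose $c$, independent of $\beta$, with $H^0\big(\bigoplus_b\mathcal R^{d_b}(-c)\big)=0$.

Since $H^1(\mathcal X,\mathcal O)=0$, the fields $\xi_{x_a}$ lift homogeneously to $\mathcal L$. So $\Phi$ lifts, and it transforms the $y_b$ by a matrix $1+O(\varepsilon)$. The reglued bundle $u^*\mathcal L$ has the same degree as $\mathcal L$ has on the special curve.

If this degree is large enough, Riemann–Roch gives a nonzero section of $u^*\mathcal L(-c)$. Pair it with the $y_b$. The result is nonzero because $\lambda(u)\ne0$. Its leading coefficient is a nonzero section of $\bigoplus_b\mathcal R^{d_b}(-c)$, a contradiction.

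Steps 4–6 prove (4), and hence Proposition 3. ∎

**Corollary 5.** *All the $S_k$ and $b_i$ are rational in $q$. The structure constants of $\star$ on $H_T^*(X)$ are polynomials in the $b_i$ whose coefficients are Laurent polynomials in $q$. In particular they are rational.*

*Proof.* The first statement follows from Proposition 3(a), Lemma 1(b) and Lemma 2. For untwisted classes, Lemma 1(c) gives
$$(\gamma_1\star\gamma_2,\gamma_3)=\langle\underbrace{s,\dots,s}_{n},\gamma_1,\gamma_2,\gamma_3\rangle_n .$$
Substitute $s=\sum b_i[F_i]$ and apply Proposition 3(b). ∎

## 5. Two congruences

This section is non-equivariant. The strata that appear are those of [GT], and the vanishing of broken contributions is in the spirit of [OP].

**Proposition 6.** *Each $N_\beta$ has integer coefficients. There is an integer $B>0$ such that, for all $\beta$ and all integral ample $D$, the operator*
$$\frac{B}{D\cdot\beta}\,[D,N_\beta]$$
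*preserves $H^*(X,\mathbb Z)/\text{torsion}$.*

*Proof.* Write $M_\beta=\overline M_{0,2}(\mathcal X,\beta)$. It is a locally closed substack of a smooth space of stable maps to projective space. Let $\mathbb L$ be the cotangent line at the first marking, put $\psi=c_1(\mathbb L)$, and set
$$\kappa=\mathrm{ev}_*(\mathbb L\otimes\mathcal O^{\rm vir})\in K_0(\operatorname{Coh}Z).$$
Let $\tau$ be the Riemann–Roch transformation of $Z$. The virtual Kawasaki–Riemann–Roch theorem ([RS, Theorem 1.3 and Corollary 1.4]; see also [To, Ton]) gives
$$\tau(\kappa)=\mathrm{ev}_*\left(\frac{\mathrm{ch}^g(\mathbb L)\,\mathrm{td}(V_0)}{\mathrm{ch}^g(\wedge_{-1}V_{\rm mov}^\vee)}\cap[IM_\beta]^{\rm vir}\right).\tag{7}$$
Here $IM_\beta$ parametrizes stable maps with an automorphism $g$. The classes $V_0$ and $V_{\rm mov}$ are the fixed and moving parts of the virtual tangent complex. The virtual class comes from the fixed part, and $\mathrm{ch}^g$ weights each eigenbundle by its eigenvalue.

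Let $\iota$ be the transposition of $Z$. Write $\equiv$ for equality modulo $\iota$-invariant classes. Call a class *diagonal* if it is supported on the diagonal of $E\times E$. Diagonal classes are $\equiv0$ and have dimension less than $2n$.

**Broken curves.** A space obtained by gluing two nonconstant maps at a node has zero virtual class. Indeed, its class is the Gysin pullback along the diagonal of $\mathcal X$, while both evaluation maps land in $X$. The excess bundle is the normal bundle of $X$ in $\mathcal X$, which is trivial.

Consequently every boundary divisor in a space of two-pointed maps contributes zero, unless both markings lie on a constant part. In that case its contribution is diagonal. The same holds for twisted maps to $\mathcal X\times B\mu_k$.

**Unbalanced components of $IM_\beta$.** Call a node *unbalanced* if its stabilizer in $\langle g\rangle$ acts nontrivially on its smoothing parameter. Such a node persists on its component of $IM_\beta$.

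Cut the curve along the orbit of this node. We get a part $C'$ containing the first marking and a collection of isomorphic trees. The trees are nonconstant by stability. After a finite étale cover, the component is obtained by gluing $C'$ to one of these trees. The invariant part of the normalization sequence identifies its virtual class with the glued class.

If $C'$ is nonconstant, this class is zero. If $C'$ is constant, stability forces it to contain both markings, and the contribution is diagonal.

**Balanced components.** Suppose all nodes are balanced and $g$ has order $k$. Then $g$ rotates the chain joining the two markings and permutes the other components freely. It acts on $\mathbb L$ by a primitive $k$-th root of unity $\zeta$.

Passing to $[C/g]$ identifies this locus with a space $M^k$ of twisted stable maps to $\mathcal X\times B\mu_k$. These maps have class $\beta/k$ and primitive, mutually inverse monodromies at the markings. The obstruction theories agree, since $R\Gamma(C,f^*T\mathcal X)^g=R\Gamma(C/g,f^*T\mathcal X)$. The class $[M^k]^{\rm vir}$ pushes forward to $\frac1k[M_{\beta/k}]^{\rm vir}$, and $\psi$ is $\frac1k$ times the pullback of $\psi$.

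Let $V_j$ be a nontrivial eigencomponent of the virtual tangent complex. It is the sum of two terms:

- a term pulled back from the smooth stack of curves with balanced $\mu_k$-action, which vanishes on the dense open substack of smooth curves;
- the index of $f^*T\mathcal X\otimes\mathcal O_j$ on $[C/g]$, where $\mathcal O_j$ is a torsion line bundle whose ages at the two markings sum to $1$.

Since $c_1(T\mathcal X)=0$, Riemann–Roch gives $\operatorname{rank}V_j=0$.

Let $\nu$ be the first Chern class of the index of $f^*T\mathcal X$ on $[C/g]$. By Grothendieck–Riemann–Roch, the first Chern class of the index of $f^*T\mathcal X\otimes(\mathcal O_j-\mathcal O)$ is unchanged if $T\mathcal X$ is replaced by a trivial bundle of the same rank. Hence $c_1(V_j)-\nu$ comes from a line bundle on the stack of curves which is trivial over smooth curves. So it is a combination of boundary divisors.

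Exchanging the markings and inverting $\mu_k$ is an involution of $M^k$ covering $\iota$. It preserves $\nu$, $c_1(V_0)$ and the virtual class. Thus every $c_1(V_j)$, including $j=0$, contributes $\equiv0$.

The integrand of (7) on this component is therefore $\zeta(1+\psi+\cdots)$, where the omitted terms of degree one contribute $\equiv0$. The primitive $k$-th roots of unity sum to $\mu(k)$, so
$$\tau_{2n}(\kappa)=N_\beta,\qquad \tau_{2n-1}(\kappa)\equiv\sum_{k\mid\beta}\frac{\mu(k)}{k^2}\,\mathrm{ev}_*\big(\psi\cap[M_{\beta/k}]^{\rm vir}\big).$$
Since $\dim Z=2n$, the cycle $\tau_{2n}(\kappa)$ is integral. This proves the first assertion.

Let $D_1,D_2$ be the two pullbacks of $D$ to $Z$. The divisor relation of [LP] says that $(D\cdot\beta')\psi=D_2-D_1$ on $M_{\beta'}$, modulo boundary divisors. Substituting gives
$$(1-\iota_*)\,\tau_{2n-1}(\kappa)=\frac{2}{D\cdot\beta}\,(D_2-D_1)\cap N_\beta .$$
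The group $K_0(\operatorname{Coh}Z)$ is generated by structure sheaves of subvarieties. Among these, only the finitely many $2n$-dimensional ones can have non-integral $\tau_{2n-1}$. So the left side has denominators bounded independently of $\beta$. Letting both sides act on $H^*(X)$ proves the second assertion. ∎

## 6. Proof of the theorem

For a primitive effective class $\alpha$, consider the operators
$$c_d=d\,L_{d\alpha}=\sum_{e\mid d}e\,N_{e\alpha}\in\operatorname{End}H^*(X).$$
Their generating series $C_\alpha(x)=\sum_dc_dx^d$ is rational. To see this, fix an ample $D$. By Corollary 5 there is a Laurent polynomial $Q\neq0$ such that $Q\sum_\alpha(D\cdot\alpha)C_\alpha(q^\alpha)$ has finite support. The sum is finite by (F4), and the supports of distinct terms $QC_\alpha(q^\alpha)$ have finite intersection. So each term has finite support. Now restrict to a coset of $\mathbb Z\alpha$ on which $Q$ is nonzero.

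The next lemma uses arguments close to those of [Mi] and [Mü].

**Lemma 7.** *There are distinct nonzero algebraic numbers $\zeta_i$ and nonzero operators $R_i$ such that $c_d=\sum_iR_i\zeta_i^d$ for all $d\ge1$. If $\zeta_i$ is not a root of unity, then $R_i$ commutes with cup product by every divisor on $H^*(X)$.*

*Proof.* For large $d$ we have $c_d=\sum P_i(d)\zeta_i^d$, with matrix polynomials $P_i$ over a number field containing the $\zeta_i$. Let $p$ be a large prime that splits completely in this field, and embed the field in $\mathbb Q_p$.

The difference $c_{p^{r+1}d}-c_{p^rd}$ is a sum of terms $eN_{e\alpha}$ with $p^{r+1}\mid e$. By Proposition 6,
$$c_{pd}\equiv c_d\pmod p,\qquad [D,c_{p^{r+1}d}-c_{p^rd}]\equiv0\pmod{p^{2r+2}}\tag{8}$$
for integral ample $D$. Since $\zeta_i^p\equiv\zeta_i$, the first congruence gives $c_d\equiv\sum P_i(0)\zeta_i^d\pmod p$. This holds for infinitely many $p$, so it is an equality.

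Now fix such a $p$. Write $\zeta_i=\theta_i\exp(l_i)$ with $\theta_i^p=\theta_i$ and $l_i\in p\mathbb Z_p$. The $\theta_i$ are distinct because $p$ is large. Divide the second congruence by $p^r$ and let $r\to\infty$. We get
$$\sum_il_i\,\theta_i^d\,[D,R_i]=0\quad\text{for all }d\geq1.$$
By Vandermonde, $l_i[D,R_i]=0$. Finally, $l_i=0$ only if $\zeta_i$ is a root of unity, and ample classes span $H^2(X)$. ∎

Each $R_i$ is a linear combination of the $c_d$, so $R_i(1)=0$. By (1) and (F2),
$$D\star{}=D\cup{}+\hbar\sum_{\alpha,i}(D\cdot\alpha)\frac{\zeta_{\alpha,i}\,q^\alpha}{1-\zeta_{\alpha,i}\,q^\alpha}\,R_{\alpha,i}.\tag{9}$$
The sum is finite, and the hypersurfaces $\zeta_{\alpha,i}q^\alpha=1$ have no common components.

Let $Y$ be an irreducible hypersurface in the torus $\operatorname{Spec}\mathbb C[\frac1\ell\Lambda]$. Put $R=R_{\alpha,i}$ if $Y$ lies in $\{\zeta_{\alpha,i}q^\alpha=1\}$, and $R=0$ if it lies in none of these hypersurfaces.

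**Lemma 8.** *If $R$ commutes with cup product by every divisor on $H^*(X)$, then the quantum product has no pole along $Y$. In particular $R=0$.*

*Proof.* By Corollary 5 it suffices to show that no $b_i$ has a pole along $Y$. The $b_i$ do not depend on equivariant parameters, so we may take $T=\mathbb S$ and $z=1$.

Choose a general point $q_0\in Y$ and an ample $D$ transverse to $Y$ at $q_0$. Restrict everything to the path $q=q_0e^{yD}$ near $y=0$. By (9), the quantum differential equation of $X$ on this path is
$$\frac{d\Psi}{dy}=D\star_\hbar\Psi=\Big(-\frac{\hbar R}{y}+\text{holomorphic}\Big)\Psi .\tag{10}$$

Let $\gamma\in\ker R$. For small $\hbar$ the operators $j+\hbar R$, $j\geq1$, are invertible. The Frobenius method therefore gives a solution $\Psi_\gamma(\hbar,y)$, holomorphic in both variables, with $\Psi_\gamma(\hbar,0)=\gamma$.

The operator $S_{-\ell}$ preserves the untwisted sector. It is rational in $q$, and by Lemma 1(a), $S_{-\ell}(\hbar,1)\Psi_\gamma$ is a meromorphic solution of (10) with parameter $\hbar-\ell$. A pole of order $j>0$ would make $j$ an eigenvalue of $(\hbar-\ell)R$. So this solution is holomorphic for all $\hbar$ outside a countable set.

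By Lemma 1(b),
$$S_{-1}(\hbar,1)=S_{\ell-1}(\hbar-\ell,1)\,S_{-\ell}(\hbar,1).$$
The first factor is a Laurent polynomial in $q$ by Proposition 3(a); it is the identity if $\ell=1$. Hence $S_{-1}(\hbar,1)\Psi_\gamma$ is holomorphic at $y=0$ for $\hbar$ outside a countable set. By Lemma 2 the coefficients of its polar part are holomorphic in $\hbar$. So they also vanish at $\hbar=0$.

At $\hbar=0$ we have $\Psi_\gamma=e^{yD}\gamma$. By hypothesis $R(D^j)=D^jR(1)=0$ for all $j$, so we may take $\gamma=D^j$. The finite sum
$$1=\sum_j\frac{(-y)^j}{j!}\,e^{yD}D^j$$
then shows that $S_{-1}(0,1)1$ is holomorphic at $y=0$. By Lemma 2, each $b_i=(S_{-1}(0,1)1,\gamma_i)_{-1}$ is holomorphic there. ∎

**Proof of (i).** By Lemmas 7 and 8, every $\zeta_{\alpha,i}$ is a root of unity. So on each ray the sequence $c_d$ is periodic, say with period $h$.

Let $a$ be coprime to $h$. For every large prime $p\equiv a\pmod h$, the integrality of the $N_\beta$ gives $c_{ad}=c_{pd}\equiv c_d\pmod p$. By Dirichlet's theorem, $c_{ad}=c_d$. Thus $c_d$ depends only on $\gcd(d,h)$. Möbius inversion now shows that $N_{e\alpha}$ acts by zero on $H^*(X)$ unless $e\mid h$. By (F2) the same holds on $H_T^*(X)$.

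Let $\Delta$ be the set of classes $\beta$ for which $N_\beta$ acts nontrivially. It is finite by (F4). Its elements are effective, and the $N_\beta$ are integral by Proposition 6. Formula (1) gives (i).

**Proof of (ii).** Suppose $Y$ lies in no hypersurface $q^\alpha=1$ with $\alpha\in\Delta$. Then $R=0$ by (i), so by Lemma 8 the structure constants have no pole along $Y$. They are rational by Corollary 5. Multiplying by a power of $\prod_{\alpha\in\Delta}(1-q^\alpha)$ therefore makes them Laurent polynomials. Their expansions contain only effective classes in $\Lambda$, which proves (ii). ∎
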